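\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\ve{\varepsilon}
\def\qb{\mathbb Q}
\def\zb{\mathbb Z}
\def\rb{\mathbb R}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cF{\mathcal F}
\def\fb{\mathfrak b}
\def\fd{\mathfrak d}
\def\fh{\mathfrak h}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\rad}{rad}
\title{The Spin of Primes and Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spin of a prime in a quadratic field of class number one is uncorrelated with the Hecke eigenvalues of any tempered cusp form on $GL_2$. The result is unconditional and saves a fixed power. In particular, the spin takes each sign equally often in every Frobenius class of a dihedral extension. The main tool is an inequality which removes the spin from a sum with arbitrary coefficients. We give an application to the $16$-ranks of class groups.
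\end{abstract}

\section{Introduction}\label{sec1}

Most of the invariants that one attaches to a prime can be read off from a Frobenius element, or from the coefficient of an $L$-function. The spins appear to be of a different nature. The first of them is the Jacobi symbol $(b/a)$, which Friedlander and Iwaniec \cite{FI} attached to a prime $p=a^2+b^2$. Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR} then defined a spin for each automorphism of a number field, and suggested that the primes of a given spin do not form a Chebotarev set. For an involution they showed that their symbol is determined by congruences. In quadratic fields it is therefore the finer symbol of \cite{FI} which is of interest.

A strong form of their suggestion is that the spin should be uncorrelated with the coefficients of every $L$-function. For Hecke characters, results of this kind go back to \cite{FI} and to Milovic \cite{Mi}. They rest on the periodicity of the characters, which is lost in higher degree. Koymans and Milovic \cite{KM} handle Frobenius classes by passing to the splitting field, but must then assume the conjecture $C_n$ of \cite{FIMR} on short character sums. For a form such as Ramanujan's $\Delta$ there is no such field to pass to. In this paper we treat $L$-functions of degree two, with no unproved hypothesis.

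Let $K$ be a quadratic field with ring of integers $\cO=\zb+\zb\omega$. For simplicity we assume that $K$ has class number one. For $\alpha=a+b\omega$ we put
\begin{equation}\label{1.1}
\spin(\alpha)=\Bigl(\frac{b}{|a|}\Bigr)\quad\text{if $a$ is odd},
\end{equation}
and $\spin(\alpha)=0$ if $a$ is even. By a \emph{sector} we mean a closed cone in $K_\rb=K\otimes\rb$, bounded by two rays, on which the norm vanishes only at the origin. The letter $\pi$ denotes prime elements of $\cO$.

Let $\Pi$ be a unitary cuspidal automorphic representation of $GL_2$ over $K$ which is tempered at all places. We write $L(s,\Pi)=\sum\lambda(\fn)N\fn^{-s}$, and $\lambda(\alpha)$ for the coefficient at the ideal $(\alpha)$.

\begin{theo}\label{thm1}
There is an absolute constant $\delta>0$ such that, for any sector $\Omega$ and any residue class $\mu\pmod M$,
\begin{equation}\label{1.2}
\sum_{\substack{\pi\in\Omega,\ |N\pi|\le x\\ \pi\equiv\mu\,(\mathrm{mod}\,M)}}\lambda(\pi)\spin(\pi)\ll x^{1-\delta}.
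\end{equation}
The implied constant depends on $K,\omega,\Pi,\Omega$ and $M$. The same bound holds if $\lambda$ is a unitary Hecke character of $K$.
\end{theo}

The theorem applies to the base change of any holomorphic newform. For example, write each prime $p\equiv1\pmod4$ as $a^2+b^2$ with $a,b>0$ and $a$ odd. Then Ramanujan's function satisfies
$$
\sum_{p\le x}\frac{\tau(p)}{p^{11/2}}\Bigl(\frac ba\Bigr)\ll x^{1-\delta}.
$$
Nothing about the zeros of $L(s,\Pi)$ or of its twists is used. Forms of Galois type give the following density theorem.

\begin{theo}\label{thm2}
Let $E/K$ be a finite Galois extension whose group has an abelian subgroup of index at most two. Then \eqref{1.2} holds with $\lambda(\pi)$ replaced by the characteristic function of any Frobenius class in $E/K$.
\end{theo}

These results have consequences for class groups. For a prime $p\equiv-1\pmod{16}$ the class number $h(-8p)$ is divisible by $8$. Put $e_p=1$ if it is divisible by $16$, and $e_p=-1$ otherwise. Cohn and Lagarias \cite{CL} conjectured that $e_p$ is governed by the splitting of $p$ in some fixed field. Milovic \cite{Mi} proved that $e_p$ takes its two values equally often, with a power saving, which he offered as evidence to the contrary.

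\begin{theo}\label{thm3}
Let $\lambda_f(p)$ be the normalized Hecke eigenvalues of a holomorphic newform $f$ of weight at least two. Then
\begin{equation}\label{1.3}
\sum_{\substack{p\le x\\ p\equiv-1\,(\mathrm{mod}\,16)}}e_p\,\lambda_f(p)\ll_f x^{1-\delta}.
\end{equation}
The same holds with $\lambda_f(p)$ replaced by the characteristic function of a Frobenius class in any Galois extension of $\qb$ whose group has an abelian subgroup of index at most two.
\end{theo}

For instance, $e_p$ is equidistributed on the primes $p\equiv-1\pmod{16}$ represented by a given primitive irreducible binary quadratic form, whenever these have positive density.

We should say plainly that this falls short of the whole question. We prove nothing for $L$-functions of degree three or more, and nothing for the spins of automorphisms of order greater than two. In degree three the method just fails, as we explain in Section~\ref{sec10}.

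The idea is as follows. The product of two spins is a Jacobi symbol modulo the determinant of the two elements. By switching to the complementary divisor, a mean square of twisted sums \emph{with} the spin, to moduli $k\asymp Q$, becomes a mean square \emph{without} the spin, to moduli $l\ll x/Q$. The sum we want reappears in the first mean square whenever $k$ is a square, so positivity bounds it by the second. For $Q$ a little below $x^{2/3}$ this succeeds, provided we can save a power in a second moment of twists of $L(s,\Pi)$.

The flipping and enlarging of moduli come from \cite{FI}, and our large sieve (Proposition~\ref{prop4.2}) is a variant of the estimates for Jacobi-twisted sums in that paper. Perfect powers play a related part in the mean values studied by Heath-Brown \cite{HB} and by Dunn and Radziwi\l\l\ \cite{DR}. The bilinear forms are treated as in \cite{FIMR}. The new step is Proposition~\ref{prop3.3} and its use for coefficients that are not periodic.

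In Section~\ref{sec2} we collect the consequences of quadratic reciprocity that we need. Section~\ref{sec3} proves the basic inequality and Section~\ref{sec4} the large sieve, which Section~\ref{sec5} applies to $L$-functions. Congruence sums and bilinear forms are estimated in Sections~\ref{sec6} and~\ref{sec7}. These are put together in Section~\ref{sec8}, and Section~\ref{sec9} deals with class groups. Throughout, $\ve$ is an arbitrarily small positive number which may change from line to line.

\section{Quadratic Reciprocity and the Spin}\label{sec2}

We identify $\alpha=a+b\omega$ with the vector $(a,b)$, and call it primitive if $\gcd(a,b)=1$. The spin vanishes on vectors which are not primitive. A \emph{quadrant} is one of the four open sets on which $a$ and $b$ have fixed signs. We put
$$
\Delta=\Delta(\alpha_1,\alpha_2)=a_1b_2-a_2b_1 .
$$
For $k\ge1$ let $\chi_k$ be the character of $(\zb/k\zb)^\times$ given by the Jacobi symbol to the odd part of $k$. Thus $\chi_{kl}=\chi_k\chi_l$.

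Let $\alpha_1,\alpha_2$ be primitive. Completing $\alpha_1$ to a basis of $\zb^2$, we see that $k\mid\Delta$ if and only if $\alpha_2\equiv\rho\alpha_1\pmod k$ for some $\rho\in(\zb/k\zb)^\times$. This $\rho$ is unique, and we define
\begin{equation}\label{2.1}
\kappa_k(\alpha_1,\alpha_2)=\begin{cases}\chi_k(\rho)&\text{if }k\mid\Delta,\\0&\text{otherwise.}\end{cases}
\end{equation}
The function $\kappa_k$ does not depend on the choice of basis of $\zb^2$. The next identity is in essence that of \cite{FI}.

\begin{lem}\label{lem2.1}
Let $\alpha_1\ne\alpha_2$ be primitive and in the same quadrant, with $a_1\equiv a_2\pmod8$ odd. Then
$$
\spin(\alpha_1)\spin(\alpha_2)=\kappa_{|\Delta|}(\alpha_1,\alpha_2).
$$
Consequently, if $kl=|\Delta|$, then
\begin{equation}\label{2.2}
\spin(\alpha_1)\spin(\alpha_2)\,\kappa_k(\alpha_1,\alpha_2)=\kappa_l(\alpha_1,\alpha_2).
\end{equation}
\end{lem}

\begin{proof}
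Changing the sign of a coordinate multiplies both spins by the same sign, so we may assume that all the coordinates are positive. The substitution $(a,b)\mapsto(a+8tb,b)$ with $t\ge0$ changes neither the spins, nor $\Delta$, nor $\rho$. For each odd prime $p\mid\Delta$ there is at most one class $t\pmod p$ for which $p\mid a_1+8tb_1$. Any common prime factor of the two first coordinates is odd and divides $\Delta$. Hence we may also assume that $\gcd(a_1,a_2)=1$, and then $\gcd(a_1a_2,\Delta)=1$.

Since $a_1\equiv a_2\pmod4$, reciprocity gives
$$
\Bigl(\frac{\Delta}{a_1a_2}\Bigr)=\Bigl(\frac{-a_2b_1}{a_1}\Bigr)\Bigl(\frac{a_1b_2}{a_2}\Bigr)=\spin(\alpha_1)\spin(\alpha_2).
$$
Since $a_1a_2\equiv1\pmod8$, the left side equals $\chi_{|\Delta|}(a_1a_2)$. This is $\chi_{|\Delta|}(\rho)$, because $a_2\equiv\rho a_1\pmod\Delta$.
\end{proof}

The lemma also yields a factorization rule; compare \cite{FI}, \cite{Mi} and \cite{Xi}. Below, $(\,\cdot/\bar n)$ is the quadratic residue symbol in $K$, and the bar denotes conjugation.

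\begin{lem}\label{lem2.2}
Let $m_0,m,n\in\cO$, with $Nn$ odd. Suppose that $m_0n$ and $mn$ satisfy the hypotheses of Lemma~\ref{lem2.1}, and put $\Delta_0=\Delta(m_0,m)$. Then
$$
\spin(mn)=\spin(m_0n)\,\kappa_{|\Delta_0|}(m_0,m)\Bigl(\frac{m_0m}{\bar n}\Bigr).
$$
\end{lem}

\begin{proof}
We have $\Delta(m_0n,mn)=n\bar n\Delta_0$. The congruence $mn\equiv\rho m_0n$ to this modulus gives $m\equiv\rho m_0\pmod{\bar n\Delta_0}$. Hence $\chi_{|\Delta_0|}(\rho)=\kappa_{|\Delta_0|}(m_0,m)$. As $m_0n$ is primitive, $m_0$ is prime to $\bar n$ and all the prime factors of $\bar n$ have degree one. Hence $\chi_{|Nn|}(\rho)=(\rho/\bar n)=(m_0m/\bar n)$. Now apply Lemma~\ref{lem2.1}.
\end{proof}

\section{Flipping the Moduli}\label{sec3}

Let $c$ be a finitely supported function on primitive vectors, and let $\|c\|^2=\sum|c(\alpha)|^2$. We define
$$
V_k(c)=\sum_{\alpha_1,\alpha_2}\overline{c(\alpha_1)}\,c(\alpha_2)\,\kappa_k(\alpha_1,\alpha_2).
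$$
Let $\wp$ run over the points of $\mathbb P^1(\zb/k\zb)$, with representatives $v_\wp$. Put $e_\wp(\alpha)=\chi_k(\rho)$ if $\alpha\equiv\rho v_\wp\pmod k$ with $\rho$ a unit, and $e_\wp(\alpha)=0$ otherwise. Then
\begin{equation}\label{3.1}
V_k(c)=\sum_\wp\Bigl|\sum_\alpha c(\alpha)e_\wp(\alpha)\Bigr|^2\ge0 .
\end{equation}
Above each $\wp$ there are $O(m^{2+\ve})$ points $\wp'$ modulo $km^2$, and $e_\wp=\pm e_{\wp'}$ on the vectors belonging to $\wp'$. Cauchy's inequality therefore gives
\begin{equation}\label{3.2}
V_k(c)\ll m^{2+\ve}V_{km^2}(c).
\end{equation}

Let $D$ be the discriminant of $K$. If $D<0$ we put $\varphi(\alpha)=\arg\alpha$ and $G=\sin$. If $D>0$ we put $\varphi(\alpha)=\frac12\log|\alpha/\bar\alpha|$ and $G=\sinh$. For $\alpha_1,\alpha_2$ in the same connected component of $K_\rb^\times$ we have
\begin{equation}\label{3.3}
|\Delta|=2|D|^{-1/2}|N\alpha_1N\alpha_2|^{1/2}\,\bigl|G(\varphi(\alpha_2)-\varphi(\alpha_1))\bigr| .
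\end{equation}

Fix a compact subset $\cR$ of one component of $K_\rb^\times$; implied constants may depend on it. A \emph{block of size $x\ge1$} is the set of primitive $\alpha\in\sqrt x\,\cR$ which lie in a given quadrant and in a given residue class modulo $8$. On a block we use a continuous branch of $\varphi$. Differences of its values are then bounded, and for $D<0$ they are bounded away from $\pm\pi$.

Every block carries a function $s(\alpha)=\pm1$ which satisfies \eqref{2.2}. This is the spin if $a$ is odd, and $(a/|b|)$ otherwise. For real $\tau,t$ we write
$$
c_{\tau,t}(\alpha)=c(\alpha)e^{i\tau\varphi(\alpha)}|N\alpha|^{it}.
$$

\begin{lem}\label{lem3.1}
Let $c$ be supported on a block of size $x$, and let $T\ge1$. Then
\begin{equation}\label{3.4}
V_l(c)\ll\Bigl(1+\frac xl\Bigr)\|c\|^2,\qquad
\frac1T\int_{-T}^TV_l(c_{\tau,t})\,d\tau\ll\Bigl(1+\frac x{lT}\Bigr)\|c\|^2 .
\end{equation}
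\end{lem}

\begin{proof}
The vector $\alpha_1$ and the value of $\Delta$ determine $\alpha_2$ modulo $\zb\alpha_1$, which leaves $O(1)$ choices in the block. Since $l\mid\Delta$ and $\Delta\ll x$, the first bound follows. For the second, majorize the interval by a non-negative function whose Fourier transform is supported in $[-1/T,1/T]$. By \eqref{3.3}, only pairs with $\Delta\ll x/T$ remain.
\end{proof}

Let $1\le Q\le x$ and $R=Cx/Q$, where $C$ is a sufficiently large constant. For $l\le R$ put $T_l=R/l$ and
\begin{equation}\label{3.5}
W_l(c)=\frac1{T_l}\iint V_l(c_{\tau,t})\Bigl(1+\frac{|\tau|}{T_l}\Bigr)^{-A}(1+|t|)^{-A}\,d\tau\,dt .
\end{equation}
Here $A\ge2$ is any fixed number.

\begin{lem}\label{lem3.2}
If $c$ is supported on a block of size $x$, then
$$
\sum_{Q\le k\le2Q}V_k(cs)\ll Q\|c\|^2+\sum_{l\le R}W_l(c).
$$
\end{lem}

\begin{proof}
Let $w\ge0$ be smooth, supported in $[\frac12,4]$ and equal to $1$ on $[1,2]$. By \eqref{3.1} it suffices to bound $\sum_kw(k/Q)V_k(cs)$. The terms with $\alpha_1=\alpha_2$ contribute $O(Q\|c\|^2)$. In the others $\Delta\ne0$, and we put $l=|\Delta|/k$. By \eqref{2.2} they contribute
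\begin{equation}\label{3.6}
\sum_{l\le R}\ \sum_{\alpha_1,\alpha_2}\overline{c(\alpha_1)}\,c(\alpha_2)\,\kappa_l(\alpha_1,\alpha_2)\,w\Bigl(\frac{|\Delta|}{lQ}\Bigr).
\end{equation}
There is no need to exclude $\alpha_1=\alpha_2$ here, since $w(0)=0$.

By \eqref{3.3}, the weight in \eqref{3.6} is a function of
$$
r=\log(|N\alpha_1N\alpha_2|/x^2),\qquad\theta=\varphi(\alpha_2)-\varphi(\alpha_1).
$$
Multiply it by fixed smooth cutoffs in $r$ and $\theta$ which equal $1$ on the ranges that occur. The resulting function $F$ is supported on $r\ll1$, $\theta\ll1/T_l$, and it satisfies $\partial_r^i\partial_\theta^jF\ll T_l^j$. Its Fourier transform is thus bounded by a multiple of the weight in \eqref{3.5}.

Fourier inversion expresses the inner sum of \eqref{3.6} as an integral of the Hermitian form $V_l$, evaluated at the pair $c_{\tau,-t}$, $c_{\tau,t}$. As the form is non-negative, this value is at most $\frac12(V_l(c_{\tau,-t})+V_l(c_{\tau,t}))$ in modulus.
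\end{proof}

We now come to the inequality on which everything rests. The spin does not occur on its right side.

\begin{prop}\label{prop3.3}
Let $c$ be supported on a block of size $x$, and let $1\le Q\le x$. Then
$$
\Bigl|\sum_\alpha c(\alpha)\spin(\alpha)\Bigr|^2\ll Q^{\frac12+\ve}\Bigl(Q\|c\|^2+\sum_{l\le R}W_l(c)\Bigr).
$$
\end{prop}

\begin{proof}
We may assume that $a$ is odd on the block. The left side is then $V_1(cs)$. By \eqref{3.2} it is $\ll Q^{1+\ve}V_k(cs)$ for every square $k$ in $[Q,2Q]$. Average over these squares, extend the sum to all $k$ by positivity, and apply Lemma~\ref{lem3.2}. (If $Q$ is bounded, first replace it by a large constant; bounded $x$ is trivial.)
\end{proof}

\section{A Large Sieve}\label{sec4}

In this section $c$ is supported on a block of size $x$. By \eqref{3.4}, the sum of $V_k(c)$ over $Q\le k\le2Q$ is $\ll(Q+x)\|c\|^2$. We need to improve on this when $Q$ is near $\sqrt x$. We begin with smaller moduli.

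\begin{lem}\label{lem4.1}
For $Q\ge1$ we have
$$
\sum_{Q\le k\le2Q}V_k(c)\ll Q^\ve\bigl(xQ^{-\frac12}+Qx^{\frac12}\bigr)\|c\|^2 .
$$
\end{lem}

\begin{proof}
Put $Y=\sqrt x$. By \eqref{3.4} we may assume that $Q\le Y$. Let $S(\theta)=\sum c(\alpha)e(\alpha\cdot\theta)$ for $\theta\in\rb^2/\zb^2$.

The functions $e_\wp$ on $(\zb/k\zb)^2$ have disjoint supports, each with at most $k$ elements. The Fourier coefficient of $e_\wp$ at $r/k$ is
$$
k^{-2}\sum_\rho\chi_k(\rho)\,e(-\rho\,r\cdot v_\wp/k).
$$
It vanishes unless the conductor of $\chi_k$ divides the exact denominator $k'$ of the point $r/k$. By Bessel's inequality,
$$
V_k(c)\le\frac1k\sideset{}{'}\sum_{r\,(\mathrm{mod}\,k)}|S(r/k)|^2,
$$
where the dash denotes this condition on $r$.

Suppose that any square of side $1/Y$ contains at most $Z$ of these points $r/k$, counted with multiplicity as $k$ varies. The two-dimensional large sieve then bounds our sum by $O(Q^{-1}Zx\|c\|^2)$. It remains to show that
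\begin{equation}\label{4.1}
Z\ll Q^\ve\bigl(Q^{\frac12}+Q^2/Y\bigr).
\end{equation}

Consider the points with $H\le k'<2H$. If such a point arises from $k$, then $k=k'n_1n_2^2$ with $n_1\mid2k'$. Its multiplicity is therefore $\ll Q^\ve(Q/H)^{1/2}$.

To count the distinct points in the square, sort them by the exact denominator of the second coordinate, say in $[J,2J)$ with $J\ll H$. There are $O(1+J^2/Y)$ values for this coordinate. For each value the number of points is $O(H/J)$, because each admissible $k'$ gives $O(1)$ points. It is also $O(1+H^2/Y)$, by the spacing of the first coordinates. Hence each range of $J$ gives $O(1+H^2/Y)$ points. Summing over dyadic $J$ and $H$ proves \eqref{4.1}.
\end{proof}

\begin{prop}\label{prop4.2}
For $Q\ge1$ we have
$$
\sum_{Q\le k\le2Q}V_k(c)\ll(xQ)^\ve\bigl(Q+Q^{\frac13}x^{\frac23}+xQ^{-\frac1{11}}\bigr)\|c\|^2 .
$$
\end{prop}

\begin{proof}
Normalize $\|c\|=1$. For $Q\le x^{11/24}$ the result follows from Lemma~\ref{lem4.1}, and for $Q\ge x$ it follows from \eqref{3.4}.

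For $Q\le x$ apply Lemma~\ref{lem3.2} to $cs$. Each $l\le R^{2/3}$ contributes $O(Q)$, by the second bound in \eqref{3.4}. The larger $l$ contribute $\ll x^\ve(xR^{-1/3}+Rx^{1/2})$ in total, by Lemma~\ref{lem4.1}. Thus
\begin{equation}\label{4.2}
\sum_{Q\le k\le2Q}V_k(c)\ll x^\ve\bigl(Q^{\frac13}x^{\frac23}+x^{\frac32}Q^{-1}\bigr).
\end{equation}
This suffices if $Q\ge x^{11/20}$. By \eqref{3.4}, it remains true for $x\le Q\ll x$.

In the remaining range we enlarge the moduli. Put $U=x^{1/2}Q^{-10/11}$, so that $U\ge1$ and $QU^2\le x$. Average \eqref{3.2} over $U\le m\le2U$. An integer has $O(x^\ve)$ representations as $km^2$, so \eqref{4.2} gives the bound
$$
x^\ve U\bigl((QU^2)^{\frac13}x^{\frac23}+x^{\frac32}(QU^2)^{-1}\bigr)=x^\ve\bigl(x^{\frac32}Q^{-\frac{13}{11}}+xQ^{-\frac1{11}}\bigr).
$$
The last term dominates, since $Q\ge x^{11/24}$.
\end{proof}

\section{Mean Values of $L$-functions}\label{sec5}

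Let $\cF_l$ be the set of characters of $(\cO/l\cO)^\times$ whose restriction to $(\zb/l\zb)^\times$ is $\chi_l$. We have $l^{1-\ve}\ll|\cF_l|\ll l^{1+\ve}$. If $c$ is supported on primitive elements prime to $l$, orthogonality gives
\begin{equation}\label{5.1}
\sum_{\psi\in\cF_l}\Bigl|\sum_\alpha c(\alpha)\psi(\alpha)\Bigr|^2=|\cF_l|\,V_l(c).
\end{equation}
Whether $\alpha$ is prime to $l$ depends only on its class $\wp$. By \eqref{3.1}, therefore, \eqref{5.1} holds with the sign $\le$ for any $c$ supported on primitive elements.

For a character $\psi$ to some modulus in $\cO$, let $X(\psi)$ be the set of Hecke characters
$$
\xi((\alpha))=\psi(\alpha)\eta(\alpha).
$$
Here $\eta$ runs over the unitary characters of $K_\rb^\times/\rb_{>0}$ for which $\psi\eta$ is trivial on the units. On each component, $\eta$ is a constant multiple of $e^{i\nu\varphi}$, and we call $\nu=\nu(\xi)$ the frequency. Given $\psi$, there are $O(1)$ characters $\xi$ with frequency in any unit interval.

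\begin{prop}\label{prop5.1}
Let $\psi_0$ be a character modulo an ideal $\fq$ of norm $q$, divisible by the conductor of $\Pi$. For $H,T\ge1$ and real $u$ we have
$$
\sum_{H\le l\le2H}\ \sum_{\psi\in\cF_l}\ \sum_{\substack{\xi\in X(\psi_0\psi)\\|\nu(\xi)|\le T}}\bigl(1+|L(\tfrac12+iu,\Pi\otimes\xi)|^2\bigr)\ll q^{1+\ve}(1+|u|)^3(HT)^{\frac{35}{12}+\ve}.
$$
\end{prop}

\begin{proof}
There are $O(H^{2+\ve}T)$ terms, so the summand $1$ is harmless. The functions $L(s,\Pi\otimes\xi)$ are entire. Their analytic conductors at $\frac12+iu$ are $O(N_0^2)$, where
$$
N_0=q(HT)^2(1+|u|)^2 .
$$
Put $N_1=N_0^{1+\ve}$ and apply the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK}. Its two sums have the same modulus. Write each ideal as the product of a part $\fn$ prime to $l\fq$ and a complementary part, and truncate at $N\fn\le N_1$. After expressing the weight as a Mellin integral, the complementary parts give an Euler product of size $O(N_0^\ve)$. Thus
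$$
L(\tfrac12+iu,\Pi\otimes\xi)\ll1+N_0^\ve\int e^{-v^2/2}\Bigl|\sum_{N\fn\le N_1}\frac{\lambda(\fn)\xi(\fn)}{N\fn^{\frac12+\ve+iu+iv}}\Bigr|\,dv ,
$$
where $\xi(\fn)=0$ unless $\fn$ is prime to $l\fq$.

Write $\fn=(d\alpha)$, with $d$ a positive integer and $\alpha$ primitive in a fixed fundamental domain for the units. The sum over $d$ has weights $O(1/d)$, and we treat it by the triangle inequality. Apart from $O(1)$ terms on the axes, the sum over $\alpha$ splits into $O(\log 2N_1)$ blocks, of sizes $y\le N_1$. Since $\lambda(\fn)\ll N\fn^\ve$, we are left with sums
$$
S(\psi,\nu)=\sum_\alpha c(\alpha)\psi(\alpha)e^{i\nu\varphi(\alpha)},\qquad\|c\|\ll N_0^\ve,
$$
in which $c$ does not depend on $l$, $\psi$ or $\nu$.

For each $\psi$, the sum of $|S|^2$ over the frequencies $\nu$ is bounded by the integral of $|S|^2+|\partial_\nu S|^2$ over $|\nu|\le2T$. The derivative is a sum of the same type. Now apply \eqref{5.1}, followed either by \eqref{3.4} or by Proposition~\ref{prop4.2}. We obtain the bound
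$$
N_0^\ve\,HT\,\min\Bigl(H+\frac{N_0}T,\ H+H^{\frac13}N_0^{\frac23}+N_0H^{-\frac1{11}}\Bigr).
$$
The minimum is $\ll N_0(HT)^{-1/12}$. Indeed, use the first entry if $T\ge(HT)^{1/12}$, and the second if $H\ge(HT)^{11/12}$.
\end{proof}

\section{Congruence Sums in the Spin}\label{sec6}

From now on $M$ is a positive integer divisible by $8D$ and by the conductor of $\Pi$ (or of the Hecke character $\lambda$). The class $\mu$ is prime to $M$ and has odd first coordinate.

Let $2\le P\le x$. Let $\Phi$ be a smooth function on $K_\rb^\times$ whose derivatives of order $j$ are $O_j(P^j)$. We assume that $\Phi$ is supported in $\cR$ and in one quadrant, at distance $\gg1/P$ from the axes. The letter $B$ denotes absolute constants. For an ideal $\fd$ with $N\fd\le P$ we consider
$$
A_\fd=\sum_{\substack{\alpha\equiv\mu\,(\mathrm{mod}\,M)\\ \fd\mid\alpha}}\lambda(\alpha/\fd)\spin(\alpha)\,\Phi(\alpha/\sqrt x).
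$$

\begin{prop}\label{prop6.1}
We have $A_\fd\ll P^Bx^{1-\frac1{140}+\ve}$.
\end{prop}

\begin{proof}
Suppose first that $\lambda$ is a Hecke character. On the class $\mu$ it is given by a smooth function. For fixed $b$, the variable $a$ runs over residue classes modulo $MN\fd$, and the spin is a real character of $a$. The P\'olya--Vinogradov inequality applies unless $|b|$ is a square times a divisor of $MN\fd$. This gives $A_\fd\ll P^Bx^{3/4+\ve}$.

Now let $\lambda$ come from $\Pi$. Put $c(\alpha)=\lambda(\alpha/\fd)\Phi(\alpha/\sqrt x)$ for the primitive $\alpha$ which occur in $A_\fd$, and $c(\alpha)=0$ otherwise. Then $c$ is supported on a block and $\|c\|^2\ll x^{1+\ve}$. We shall prove that
\begin{equation}\label{6.1}
\sum_{l\le R}W_l(c)\ll P^Bx^{1+\ve}R^{\frac{23}{12}} .
\end{equation}
Granting this, Proposition~\ref{prop3.3} gives
$$
|A_\fd|^2\ll P^Bx^{1+\ve}\bigl(Q^{\frac32}+Q^{\frac12}(x/Q)^{\frac{23}{12}}\bigr),
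$$
and the choice $Q=x^{23/35}$ completes the proof.

We turn to \eqref{6.1}. Taking $A$ large in \eqref{3.5}, we may restrict to $|\tau|\le T_lx^\ve$ and $|t|\le x^\ve$.

Our first task is to pass to multiplicative characters. Given $l$, write $\alpha=\gamma\beta$, where $\gamma$ is a chosen generator of the part of $(\alpha)$ composed of primes dividing $lN\fd$. Then $\gamma$ is primitive, prime to $M$ and divisible by $\fd$. The element $\beta$ is primitive and prime to $lMN\fd$; conversely, $\gamma\beta$ is primitive for every such $\beta$. There are $O(x^\ve)$ possibilities for $\gamma$. Hence
$$
V_l(c_{\tau,t})\ll x^\ve\sum_\gamma V_l(c^\gamma_{\tau,t}),
$$
where $c^\gamma$ is the restriction of $c$ to the elements with the given $\gamma$.

Put $g=|N\gamma|$, $h=\gcd(l,g)$ and $l=hl'$. Let $\fh$ be the ideal $(h,\bar\gamma)$, which has norm $h$. We have $\Delta(\gamma\beta_1,\gamma\beta_2)=\pm g\Delta(\beta_1,\beta_2)$, which is divisible by $l$ exactly when $l'\mid\Delta(\beta_1,\beta_2)$. In that case, the congruence $\gamma\beta_2\equiv\rho\gamma\beta_1\pmod l$ gives $\beta_2\equiv\rho\beta_1\pmod{l'\fh}$. Therefore
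$$
\kappa_l(\gamma\beta_1,\gamma\beta_2)=\kappa_{l'}(\beta_1,\beta_2)\Bigl(\frac{\beta_1\beta_2}{\fh}\Bigr).
$$

Apply \eqref{5.1} to the modulus $l'$. Detect the condition $\gamma\beta\equiv\mu$ by characters modulo $M$, and use $\lambda(\alpha/\fd)=\lambda(\gamma/\fd)\lambda(\beta)$. We get
\begin{equation}\label{6.2}
V_l(c^\gamma_{\tau,t})\ll\frac{x^\ve}{l'}\sum_{\psi_0}\sum_{\psi\in\cF_{l'}}\Bigl|\sum_\beta\lambda(\beta)\psi_0\psi(\beta)\Psi(\gamma\beta/\sqrt x)\Bigr|^2 .
\end{equation}
Here $\Psi(z)=\Phi(z)e^{i\tau\varphi(z)}|Nz|^{it}$, and $\psi_0$ runs over the products of $(\,\cdot/\fh)$ with the characters modulo $M$.

Next we introduce the $L$-functions. Let $\tilde\Psi(\eta,s)=\int\Psi(z)\overline{\eta(z)}|Nz|^s\,d^\times z$. By Poisson summation over the units and Mellin inversion, the sum over $\beta$ in \eqref{6.2} is a constant multiple of
$$
\sum_{\xi\in X(\psi_0\psi)}\eta(\gamma)\int_{(2)}\tilde\Psi(\eta,s)\Bigl(\frac xg\Bigr)^s\sum_\fb\frac{\lambda(\fb)\xi(\fb)}{N\fb^s}\,ds ,
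$$
where $\fb$ runs over the primitive ideals prime to $lMN\fd$.

The Dirichlet series equals $L(s,\Pi\otimes\xi)$ times an Euler product. Writing $\sigma=\operatorname{Re}s$, the factors of this product are $1+O(p^{-2\sigma})$ for $p\nmid lMN\fd$, and $1+O(p^{-\sigma})$ for the other $p$. The product is therefore holomorphic and $O(x^\ve)$ for $\sigma\ge\frac12+\ve$.

Move the contour to $\sigma=\frac12+\ve$. The transform $\tilde\Psi$ is bounded. It is negligible unless both $|\nu(\xi)-\tau|$ and $|\operatorname{Im}s|$ are at most $Px^\ve$. Moreover, Cauchy's formula gives
$$
L(\tfrac12+\ve+iy,\Pi\otimes\xi)\ll1+\int|L(\tfrac12+iu,\Pi\otimes\xi)|e^{-(u-y)^2}du .
$$
Up to a negligible error, \eqref{6.2} is thus
$$
\ll P^Bx^\ve\,\frac x{gl'}\sum_{\psi_0}\sum_{\psi\in\cF_{l'}}\ \sum_{\substack{\xi\in X(\psi_0\psi)\\|\nu(\xi)-\tau|\le Px^\ve}}\ \int_{|u|\le Px^\ve}\bigl(1+|L(\tfrac12+iu,\Pi\otimes\xi)|^2\bigr)du .
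$$

Finally we sum over the moduli. Fix $\gamma$ and $h$, and let $l'$ run over $[H,2H]$. Then $T_l\asymp T$, where $HT=R/h$. The average over $\tau$ in \eqref{3.5} gives a factor $O(Px^\ve/T)$, and leaves the frequencies $\nu\ll PTx^\ve$. By Proposition~\ref{prop5.1} with $q\asymp h$, these terms contribute to \eqref{6.1}
$$
\ll P^Bx^\ve\,\frac xg\,h\Bigl(\frac Rh\Bigr)^{\frac{23}{12}}=P^Bx^{1+\ve}R^{\frac{23}{12}}g^{-1}h^{-\frac{11}{12}} .
$$
For each $g$ there are $O(x^\ve)$ choices of $\gamma$, $h$ and dyadic $H$. Every prime factor of $g$ divides $hN\fd$, so $h\ge\rad(g)/P$. Since $\sum_gg^{-1}\rad(g)^{-11/12}$ converges, we obtain \eqref{6.1}.
\end{proof}

\section{Bilinear Forms with Spin}\label{sec7}

We keep $\Phi$, $M$ and $\mu$ as above. Let $X_1\ge X_2\ge1$, with $X_1X_2\asymp x$. For coefficients with $|v_\fm|,|w_\fn|\le1$ we put
$$
\mathcal B=\sum_{X_1\le N\fm<2X_1}\ \sum_{X_2\le N\fn<2X_2}v_\fm w_\fn\sum_{\substack{(\alpha)=\fm\fn\\ \alpha\equiv\mu\,(\mathrm{mod}\,M)}}\spin(\alpha)\Phi(\alpha/\sqrt x).
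$$

\begin{prop}\label{prop7.1}
We have $\mathcal B\ll P^Bx^{1+\ve}X_2^{-1/12}$.
\end{prop}

\begin{proof}
Write $\alpha=mn$, where $m$ generates $\fm$ and lies in a fixed fundamental domain. The conjugates of $m$ and $n$ then have sizes $\asymp\sqrt{X_1}$ and $\asymp\sqrt{X_2}$ respectively. We may assume that $m$ and $n$ are primitive.

Restrict $m$ to one class modulo $M$, which fixes the class of $n$. Restrict it also to one of $O(P)$ sectors whose width is a small multiple of $1/P$. By Hecke's theorem, this class and sector contain a prime element $m_0$ of degree one, with norm larger than that of every $m$ and $n$. Whenever $\Phi(mn/\sqrt x)\ne0$, the element $m_0n$ is primitive, congruent to $mn$ modulo $8$, and in the same quadrant. Lemma~\ref{lem2.2} therefore gives
$$
\spin(mn)=s_1(m)s_2(n)\Bigl(\frac m{\bar n}\Bigr),\qquad|s_1|,|s_2|\le1 .
$$
This also holds if $mn$ is not primitive, for then $m$ and $\bar n$ have a common factor and both sides vanish.

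We separate $m$ from $n$ in $\Phi$ by Fourier inversion on $K_\rb^\times$, at the cost of a factor $P^B$. It remains to estimate
$$
S=\sum_m\sum_nv(m)w(n)\Bigl(\frac m{\bar n}\Bigr),\qquad|v|,|w|\le1 .
$$
By H\"older's inequality,
$$
|S|^6\ll X_2^5\sum_n\Bigl|\sum_mv(m)\Bigl(\frac m{\bar n}\Bigr)\Bigr|^6\ll x^\ve X_2^5\sum_z\Bigl|\sum_n\epsilon(n)\Bigl(\frac z{\bar n}\Bigr)\Bigr| .
$$
Here $|\epsilon(n)|=1$, and $z=m_1\cdots m_6$ may be allowed to run over a full box of side $O(X_1^3)$.

Now apply Cauchy's inequality and sum over $z$ first. There are $O(X_2^{1+\ve})$ pairs $n_1,n_2$ for which $(n_1n_2)$ is the square of an ideal, and these we estimate trivially. For the other pairs, $(z/\bar n_1\bar n_2)$ is a non-principal character with period $O(X_2^2)$ in each coordinate. Its sum over the box is $O(X_1^3X_2^2)$. Hence
$$
|S|^6\ll x^\ve X_2^5X_1^3\bigl(X_2X_1^6+X_2^4X_1^3\bigr)^{\frac12}\ll x^\ve(X_1X_2)^6X_2^{-\frac12}.\qedhere
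$$
\end{proof}

\section{Conclusion of Proof}\label{sec8}

We first prove Theorem~\ref{thm1}. Splitting the progression, we may assume that $M$ and $\mu$ are as in Section~\ref{sec6}; the classes not prime to $M$ contribute $O(1)$.

Define $\Lambda_\Pi$ and $\mu_\Pi$ to be the coefficients of $-L'/L(s,\Pi)$ and $1/L(s,\Pi)$, and similarly for a Hecke character. These are $O(N\fn^\ve)$, and $\Lambda_\Pi(\fp)=\lambda(\fp)\log N\fp$. Higher prime powers contribute $O(x^{1/2+\ve})$ to our sums. By partial summation, it suffices to bound the sum of $\Lambda_\Pi(\alpha)\spin(\alpha)$ over those $\alpha\equiv\mu\pmod M$ in $\Omega$ which have $x/2<|N\alpha|\le x$.

We split this region into quadrants, and replace the characteristic function of each piece by $\Phi(\alpha/\sqrt x)$, with $\Phi$ as in Section~\ref{sec6}. For $P\le\sqrt x$ this costs $O(x^{1+\ve}/P)$. Then we use Vaughan's identity
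$$
\Lambda_\Pi=\Lambda_{\le U}+\mu_{\le U}*(\lambda\log N)-\Lambda_{\le U}*\mu_{\le U}*\lambda+\Lambda_{>U}*\mu_{>U}*\lambda,
$$
where the subscripts restrict the norms in $\Lambda_\Pi$ and $\mu_\Pi$, and $P\le U\le x^{1/4}$.

The first term contributes nothing for large $x$. The second and third give sums $A_\fd$ with $N\fd\le U^2$, the logarithm being absorbed into $\Phi$. To these we apply Proposition~\ref{prop6.1}, with $U^2$ in place of $P$. The last term gives bilinear forms with $X_2\gg U$. Altogether we obtain the bound
$$
x^{1+\ve}\bigl(P^{-1}+U^{2B+2}x^{-\frac1{140}}+P^BU^{-\frac1{12}}\bigr).
$$
Take $U=P^{12(B+1)}$, and let $P$ be a sufficiently small absolute power of $x$. This proves Theorem~\ref{thm1}.

For Theorem~\ref{thm2}, expand the characteristic function of the class in irreducible characters of $\mathrm{Gal}(E/K)$. Those of degree one are Hecke characters. The others have degree two and are induced from the abelian subgroup. By \cite[\S12]{JL}, each of these corresponds to a cuspidal representation of $GL_2$ over $K$, which is tempered. Theorem~\ref{thm1} applies to every term. \qed

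\section{Relating Spins and Class Groups}\label{sec9}

We take $K=\qb(\sqrt2)$ and $\omega=\sqrt2$, and use the following criterion of Leonard and Williams \cite{LW}, reproved by Milovic \cite{Mi}.

\begin{lem}\label{lem9.1}
Let $p\equiv-1\pmod{16}$ be prime. If $p=a^2-2b^2$ with $a>0$ and $a\equiv1\pmod{16}$, then $e_p=(b/a)$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $\epsilon=3+2\sqrt2$, which generates the totally positive units. Let $\Omega$ be the sector of totally positive $\alpha$ with $1\le\alpha/\bar\alpha\le\epsilon^8$. Each of the two prime ideals above $p\equiv-1\pmod{16}$ has exactly four generators in $\Omega$, say $\pi,\epsilon\pi,\epsilon^2\pi,\epsilon^3\pi$.

For any of these, $b$ is odd and $a\equiv\pm1\pmod8$. Multiplication by $\epsilon$ replaces $a$ by $3a+4b\equiv-a\pmod8$. Multiplication by $\epsilon^2$ replaces it by $17a+24b\equiv a+8\pmod{16}$. Hence exactly one of the four generators has $a\equiv1\pmod{16}$. Conversely, if $a\equiv1\pmod{16}$ and $b$ is odd, the norm is $\equiv-1\pmod{16}$.

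By Lemma~\ref{lem9.1}, the sum in \eqref{1.3} is therefore
$$
\frac12\sum_{\substack{\pi\in\Omega,\ N\pi\le x\\ a\equiv1\,(\mathrm{mod}\,16),\ b\ \mathrm{odd}}}\lambda_f(N\pi)\spin(\pi).
$$
Here $\lambda_f(N\pi)$ is the Hecke eigenvalue at $(\pi)$ of the base change of $f$ to $K$ \cite{La}. This base change is cuspidal, because a newform of weight at least two is not induced from a real quadratic field. It is tempered by Deligne's theorem \cite{De}. So Theorem~\ref{thm1} applies.

For a Frobenius class in $E/\qb$, we argue in the same way, applying Theorem~\ref{thm2} to $EK/K$. The Galois group of this extension is a subgroup of $\mathrm{Gal}(E/\qb)$, so it also has an abelian subgroup of index at most two.
\end{proof}

The remark in the introduction about binary quadratic forms is the case in which $E$ is a ring class field.

\section{Higher Degrees}\label{sec10}

The degree of the $L$-function enters our argument through Proposition~\ref{prop5.1}. What is needed there is an exponent smaller than $3$, whereas the Lindel\"of hypothesis predicts the exponent $2$. In degree three, the approximate functional equation has length $(HT)^3$. No large sieve inequality for general coefficients can then give an exponent below $3$, so we miss this case by an arbitrarily small power.

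There is a classical reason to care about it. For $p\equiv5\pmod8$, the class number $h(-4p)$ is congruent to $2$ or $6$ modulo $8$, and a congruence of Gauss relates the choice to $(\frac{p-1}2)!$ modulo $p$. Matthews' formula \cite{Ma} expresses this factorial through the spin and the quartic Gauss sum. The Dirichlet series of quartic Gauss sums has a functional equation of degree three. We have not been able to settle the following question.

\medskip
\noindent{\bf Problem}. Is $h(-4p)\equiv2\pmod8$ for one half of the primes $p\equiv5\pmod8$?

\end{document}
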